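\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\renewcommand{\H}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bs}{\backslash}
\newcommand{\from}{\colon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\dev}{dev}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Surface Subgroups in Every Homology Class for Cocompact Lattices of Isometries of $\H^n$}
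\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every integral second homology class of a closed oriented hyperbolic $n$-manifold, $n\ge4$, is carried by a nearly Fuchsian surface subgroup, and that every genus above a constant multiple of the size of the class occurs. For $n=4$ the Euler number of the normal bundle can be prescribed as well, subject to the necessary parity condition. We also determine the classes so obtained in the other rank-one locally symmetric manifolds. This strengthens the existence theorems of Kahn--Rao and Hamenst\"adt.
\end{abstract}

\tableofcontents

\section{Introduction}

By a \emph{surface subgroup} we mean a subgroup isomorphic to the fundamental group of a closed oriented surface of genus at least two. In the fundamental group of an aspherical manifold $M$, such a subgroup has a genus and a class in $H_2(M;\Z)$. We ask which genera and classes occur.

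Kahn and Markovi\'c \cite{KM12} found nearly Fuchsian surface subgroups in all closed hyperbolic $3$-manifolds. Hamenst\"adt \cite{Ham15} found surface subgroups in the cocompact lattices of the rank-one groups other than $\SO(2m,1)$, and Kahn and Rao \cite{KR25} settled $\SO(2m,1)$ for $m\ge2$. The method has also been applied to cusped $3$-manifolds \cite{KW21} and in higher rank \cite{KLM24}, and Lafont, Rao and Sun \cite{LRS26} have used it to prescribe finite quotients. The closest results to ours are in dimension three. There Liu and Markovi\'c \cite{LM15} represented a multiple of every second homology class by a quasi-Fuchsian surface, and Liu \cite{Liu19} removed the multiple. The constructions of \cite{Ham15,KR25} do not control the homology class or the genus.

Call a map $f$ from a closed, connected, oriented hyperbolic surface $S$ to a hyperbolic manifold an \emph{$\epsilon$-geodesic immersion} if its lift $\H^2\to\H^n$ is $\epsilon$-close in $C^2$, on every unit disc, to a totally geodesic isometric embedding. For small $\epsilon$ the lift sends geodesics to curves of small curvature, which are uniform quasigeodesics. So $f$ is $\pi_1$-injective and its image is a quasiconvex surface subgroup. We write $|\alpha|$ for the word length of $\alpha\in H_2(M;\Z)$ in a fixed finite generating set. Our main theorem is the following.

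\begin{thm}\label{main}
Suppose $M$ is a closed oriented hyperbolic $n$-manifold with $n\ge4$, and $\epsilon>0$. There is a constant $K=K(M,\epsilon)$ such that for every $\alpha\in H_2(M;\Z)$ and every integer $g\ge K(1+|\alpha|)$, there is an $\epsilon$-geodesic immersion $f\from S\to M$ with $S$ of genus $g$ and $f_*[S]=\alpha$.
\end{thm}

By Selberg's lemma this contains the main theorem of \cite{KR25}. For $n\ge5$ a small perturbation makes $f$ an embedding, and the normal bundle is determined by $\langle w_2(M),\alpha\rangle$. For $n=4$ the normal bundle has an Euler number, which is congruent to $\alpha\cdot\alpha$ modulo $2$. In large genus there is no other restriction.

\begin{thm}\label{euler}
Suppose $n=4$. We can choose $K$ so that, whenever $e\equiv\alpha\cdot\alpha\pmod2$ and $g\ge K(1+|\alpha|+|e|)$, the immersion in Theorem \ref{main} can be taken to have normal Euler number $e$.
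\end{thm}

For small $\epsilon$ the cover of $M$ associated to $S$ is the total space of the normal bundle. Thus every closed oriented hyperbolic $4$-manifold is covered by plane bundles of any given even Euler number, over surfaces of all large genera. That nontrivial plane bundles can be hyperbolic goes back to \cite{GLT88}.

Now let $X$ be any rank-one symmetric space of non-compact type, scaled so that its largest sectional curvature is $-1$. A \emph{real plane} in $X$ is a totally geodesic plane of curvature $-1$. We define $\epsilon$-geodesic immersions by comparison with isometric embeddings onto real planes.

\begin{thm}\label{rankone}
Suppose $\dim X\ge3$ and $M=\Gamma\bs X$, where $\Gamma$ is a torsion-free cocompact lattice in the identity component of the isometry group. If $X$ is not the complex hyperbolic plane, the conclusion of Theorem \ref{main} holds for $M$. If it is, the conclusion holds for the classes $\alpha$ with $\langle c_1(M),\alpha\rangle=0$, and for small $\epsilon$ no other class is represented by an $\epsilon$-geodesic immersion.
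\end{thm}

The bounds on $g$ are optimal up to the constant. Indeed the Gromov norm is a norm on $H_2(M;\R)$ and is at most $4g-4$ on $\alpha$, while $|e|$ is bounded by the integral of the normal curvature. We do not find the best constant. In particular we do not decide whether $\pi_1$-injective surfaces approach the Gromov norm (compare \cite{Cal08}). Nor do we treat manifolds with cusps.

There is a reason why the pants of \cite{KR25} cannot give Theorem \ref{main}. Each of them carries a nearly parallel normal frame, and along a common cuff two such frames differ by a nearly constant rotation. So a surface made of them has trivial normal bundle, and $w_2(M)$ vanishes on its class. But there are closed hyperbolic $4$-manifolds containing a class of odd self-intersection \cite{MRS20}. We must therefore allow \emph{twisted} pants, whose cuffs have large monodromy. In dimension four the feet on such a cuff are confined to two antipodal caps. This is the obstruction to matching described in \cite{KR25}, so we arrange never to solve a matching problem on a twisted cuff.

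Our construction has four steps.
\begin{enumerate}
\item Represent $\alpha$ by a finely triangulated surface, and choose one long geodesic segment for each vertex. Each triangle then gives a twisted pair of pants. These pants form a closed surface in the class $\alpha$, but the surface is folded along every cuff.
\item Open each fold, and attach to its two sides the same tree of pants with opposite orientations. The monodromy is halved at each level of the tree, so the new folds are along cuffs with almost trivial monodromy.
\item Replace each new fold by a \emph{hinge}. This is a null-homologous, nearly geodesic surface with two boundary curves, which leaves the same closed geodesic in two prescribed directions.
\item Adjust the genus with further hinges, and the Euler number by changing how the monodromy is halved.
\end{enumerate}
The hinges come from equidistribution of feet and Hall's theorem, as in \cite{KM12}. Following \cite{KW21} we count third connections, and we use the idea of \cite{KR25} that the estimated foot measure is invariant under the centralizer and has no gaps. The idea of absorbing a formal cycle of pants into an equidistributed family, and of connecting surfaces by cut-and-paste, is from \cite{KM15,LM15}. Step 1 takes the place of the good pants homology computed in those papers, and its cancellations resemble the square lemma of \cite{KM15}.

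Section \ref{sec:geometry} defines twisted pants and shows that well-glued pants give nearly geodesic immersions. Section \ref{sec:feet} estimates the measure on feet and builds the hinges. Section \ref{sec:final} carries out the four steps.

\section{Some geometry of twisted pants}\label{sec:geometry}

We work throughout in the setting of Theorem \ref{rankone}. The letters $C,c$ denote positive constants that depend only on $M$ and may change from line to line. The parameter $R$ is large and the parameter $\delta$ is small, both in terms of $M$.

\subsection{The structure of the isometry group}

Write $X=\H^n_{\mathbb F}$, with $n\ge2$, and let $\cG$ be the identity component of its isometry group. We call elements of $\cG$ \emph{frames}. Fix a real plane $\H^2\subset X$, a point $o\in\H^2$, and an orthonormal basis $(e_1,e_2)$ of $T_o\H^2$. The transvections along $\H^2$ generate a subgroup $\cH\cong\PSL_2(\R)$, which we identify with the oriented frame bundle of $\H^2$. It contains the translations $a_t$ along $e_1$, the clockwise rotation $r$ about $o$ by $2\pi/3$, and the rotation $w$ about $o$ by $\pi$.

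Let $\cZ$ and $\cM$ be the pointwise stabilizers in $\cG$ of $\H^2$ and of the axis of $a_t$, and let $\cB=\{a_t\}\cM$. The group $\cZ$ commutes with $\cH$. The space
\[
V=\Gamma\bs\cG/\cZ
\]
is the bundle over $M$ of orthonormal pairs tangent to real planes. We use the following standard facts.
\begin{enumerate}
\item The group $\cM$ is connected, and $\cM/\cZ$ is the unit sphere in the orthogonal complement of $\mathbb Fe_1$, a space of dimension $p=(n-1)\dim_\R\mathbb F\ge2$. If $p\ge3$, it follows that $\cZ$ is connected and that the fiber of $V\to M$ is simply connected. If $p=2$, then $X$ is $\H^3_\R$ or $\H^2_\C$ and $\cZ$ is trivial.
\item There is an isometry $\sigma$ fixing $o$ whose differential is $1$ on $\mathbb Fe_1$ and $-1$ on its complement. It commutes with $\cB$, and it lies in $\cM$ unless $\mathbb F=\R$ and $n$ is even.
\end{enumerate}
Let $j=\sigma$ if $\sigma\in\cM$, and $j=\mathrm{diag}(1,-1,-1,1,\dots,1)$ otherwise. Then $j\in\cM$ is an involution that acts on $\H^2$ as the reflection in the axis of $a_t$. The isometry $\zeta=\sigma j$ fixes $\H^2$ pointwise, so it commutes with $\cH$.

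Give $\cG$ a left-invariant Riemannian metric that is invariant under conjugation by every isometry fixing $o$, and put $|u|=d(1,u)$. For $b\in\cB$, let $\|b\|$ be the distance to $1$ in the induced metric on $\cB$, which is bi-invariant. If $\gamma\in\cG$ has positive translation length, it is conjugate to some $a_{2R}b\in\cB$ that translates in the positive direction, and we put $\dev(\gamma)=\|b\|$. This number is unchanged by inversion and by conjugation by isometries.

We need the Anosov closing lemma for the frame flow. It follows from the contraction of the horospherical subgroups; compare \cite[Section 2.1]{KR25}.

\begin{lem}\label{closing}
Suppose $b_1,b_2\in\cB$ translate in the positive direction by sufficiently large amounts $t_1,t_2$, and $|u_1|,|u_2|\le\delta$. Then $b_1u_1b_2u_2=vbv^{-1}$ with $b\in\cB$ and $d(b,b_1b_2)\le C\delta$. Moreover
\[
d(a_t,va_t)\le C\delta\quad(0\le t\le t_1),\qquad
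d(b_1u_1a_t,vb_1a_t)\le C\delta\quad(0\le t\le t_2).
\]
\end{lem}

\subsection{Preliminary definitions}

\subsubsection{The perfect pants}

Choose $L=R+O(1)$ so that $a_Lr^{-1}w$ has translation length $R$. For $i\in\Z/3\Z$ put
\[
p_i=r^ia_Lwr^i,\qquad c_i=p_ip_{i+1}^{-1}.
\]
The $c_i$ generate the Fuchsian group of the \emph{perfect pants}, whose three cuffs have length $2R$. The segments $[o,p_io]$ project to the edges of a theta graph, the \emph{spine}, and every point of the pants is within $C$ of it.

We have $c_0=(a_Lr^{-1}w)^2$. Let $k\in\cH$ be the frame on the axis of $c_0$ nearest to $o$, pointing in the direction of translation. Then $|k|\le C$, and
\begin{equation}\label{eq:perfect}
\begin{gathered}
p_0=ka_Rk^{-1}r,\qquad p_1=ka_{-R}k^{-1}r,\\
p_{i+1}=rp_ir,\qquad jp_ij=p_{-i},\qquad rjk=kwj.
\end{gathered}
\end{equation}
The last identity says that the reflection $rj$ reverses the axis of $c_0$ and fixes $ko$. The shortest arcs between the cuffs are the \emph{seams}. They have length comparable to $e^{-R/2}$, and they meet the axis of $c_0$ at the points $ka_to$ with $t\in R/2+R\Z$.

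\subsubsection{Pants, slots and twists}

For $h\in\cG$ let
\[
\rho_i(h)=\inf\{|u|+|u'| : h=up_iu'\}.
\]
Note that $|\rho_i(uhu')-\rho_i(h)|\le|u|+|u'|$.

\begin{defn}
A \emph{$\delta$-pants} $\Pi$ consists of frames $(x;y_0,y_1,y_2)$, taken up to the left action of $\Gamma$, and elements $z_i\in\cZ$, such that the $y_i$ lie in one $\Gamma$-orbit and $\rho_i(x^{-1}y_iz_i^{-1})<\delta$. It is \emph{untwisted} if every $z_i=1$. Its $i$-th \emph{slot} is the pair $(\gamma_i,\xi_i)$, up to the action of $\Gamma$, where
\[
\gamma_i=y_iy_{i+1}^{-1}\in\Gamma,\qquad \xi_i=xr^ik .
\]
We call $\gamma_i$ the \emph{cuff}, $\xi_i$ the \emph{foot}, and $z_iz_{i+1}^{-1}$ the \emph{twist} of the slot.
\end{defn}

The homomorphism $c_i\mapsto\gamma_i$ determines a homotopy class of maps from the perfect pants to $M$. Replacing $(x;y_i)$ by $(xr;y_{i+1}r^{-1})$ and $z_i$ by $z_{i+1}$ \emph{rotates} the three slots. The \emph{reverse} $\overline\Pi$ has frames $(xj;y_{-i}j)$ and elements $jz_{-i}j$. It is the same map with the opposite orientation. By \eqref{eq:perfect}, reversal changes a slot $(\gamma,\xi)$ to $(\gamma^{-1},\xi wj)$.

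Write $x^{-1}y_i=u_ip_iz_iu_i'$ with $|u_i|+|u_i'|<\delta$. To the edge $[o,p_io]$ we associate the isometric embedding $xu_i|_{\H^2}$, and we extend this equivariantly to the universal cover of the spine. We call these embeddings the \emph{planes} of $\Pi$. Two embeddings $g|_{\H^2}$ and $g'|_{\H^2}$ are \emph{$\delta$-close at $q$} if $d(gh\cZ,g'h\cZ)\le\delta$ for the frames $h\in\cH$ at $q$. They are then $C\delta$-close at every point within a bounded distance of $q$. At each vertex of the spine, the three planes are $C\delta$-close.

A frame $\hat\xi$ is an \emph{axis frame} for $\gamma$ if $\hat\xi^{-1}\gamma\hat\xi$ lies in $\cB$ and translates in the positive direction. The axis frames form a coset of $\cB$.

\begin{lem}\label{slot}
Let $(\gamma,\xi)$ be a slot of a $\delta$-pants, with twist $z$, and let $\hat\xi$ be the axis frame nearest to $\xi$. Then
\[
d(\xi,\hat\xi)\le C\delta,\qquad d(\hat\xi^{-1}\gamma\hat\xi,\,a_{2R}z)\le C\delta .
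\]
For $|t|\le4R$, the plane of the nearest edge sends the frame of the perfect cuff at distance $t$ from the foot to within $C\delta$ of $\hat\xi a_t\cZ$.
\end{lem}

\begin{proof}
By rotation we may consider the slot $i=0$. By \eqref{eq:perfect},
\[
\xi^{-1}\gamma\xi=v_0\,(a_Rz_0)\,v_1\,(a_Rz_1^{-1})\,v_2,\qquad |v_l|\le C\delta .
\]
Modulo $\cZ$, the planes send the two halves of the perfect cuff to $\xi v_0a_t$ and $\xi v_0a_Rz_0v_1a_t$, where $0\le t\le R$. Apply Lemma \ref{closing}, and then equivariance.
\end{proof}

This proof does not use that the $y_i$ lie in one orbit, so it applies to any frames with $\rho_i(x^{-1}y_iz_i^{-1})$ small.

\begin{lem}\label{lipschitz}
Suppose $\rho_i(h_i)$ and $\rho_{i+1}(h_{i+1})$ are small. Replacing one of $h_i,h_{i+1}$ by its product with small elements $u$ on the left and $u'$ on the right changes $\dev(h_ih_{i+1}^{-1})$ by at most $C(|u|+|u'|)$.
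\end{lem}

\begin{proof}
Take $i=0$. By Lemma \ref{slot}, $h_0h_1^{-1}=gbg^{-1}$ and $h_0=ga_Rg'$, where $g,g'$ are bounded and $b\in\cB$ is close to $a_{2R}$. Then $uh_0u'h_1^{-1}$ is conjugate to $a_R(g'u'g'^{-1})(a_{-R}b)(g^{-1}ug)$, and Lemma \ref{closing} applies. Changing $h_1$ is the same.
\end{proof}

\subsubsection{Assemblies}

Two slots are \emph{$\delta$-matched with shear $s$} if they have representatives $(\gamma,\xi)$ and $(\gamma^{-1},\xi')$ with
\[
d(\xi',\,\xi a_sw\cZ)\le\delta .
\]
For $s\in\{0,1\}$ this relation is symmetric, up to multiplying $\delta$ by a constant. Since $wjw=j$, reversing both pants preserves a match of shear $0$. It does not preserve a match of shear $1$.

A \emph{$\delta$-assembly} is a finite collection of $\delta$-pants, possibly with repetitions, in which some slots are grouped into disjoint pairs, each $\delta$-matched with shear $0$ or $1$. The other slots are \emph{free}, and the assembly is \emph{closed} if there are none. Its \emph{graph} has a vertex for each pants and an edge for each pair. We glue copies of the perfect pants in the same pattern and with the same shears. This gives an oriented hyperbolic surface $S$, whose Euler characteristic is minus the number of pants.

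\subsection{Pants with a given cuff}

\begin{lem}\label{extend}
Suppose $\gamma\in\Gamma$ and $\xi^{-1}\gamma\xi=a_{2R}\beta_0\beta_1$ with $\beta_0,\beta_1\in\cB$. Put
\[
x=\xi k^{-1},\qquad y_0=\xi a_R\beta_0k^{-1}r,\qquad y_1=\gamma^{-1}y_0 .
\]
\begin{enumerate}[(a)]
\item Suppose $\beta_0,\beta_1$ are within $\delta$ of $z\in\cZ$, and $y_2\in\Gamma y_0$ has $\rho_2(x^{-1}y_2)<\delta$. Then $(x;y_0,y_1,y_2)$ is a $C\delta$-pants with slot $(\gamma,\xi)$ and with twists $z^2,z^{-1},z^{-1}$.
\item Suppose $\beta_0=\beta_1=\beta$ is small and $y_2=xp_2$. Then $\rho_i(x^{-1}y_i)\le C\|\beta\|$ for each $i$, and $\dev(y_1y_2^{-1})$ and $\dev(y_2y_0^{-1})$ are at most $\|\beta\|+Ce^{-R/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:perfect}, $x^{-1}y_0=k\beta_0k^{-1}p_0$ and $x^{-1}y_1=k\beta_1^{-1}k^{-1}p_1$. This gives (a), with $(z_0,z_1,z_2)=(z,z^{-1},1)$, and the first claim of (b).

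In (b), $y_0y_2^{-1}$ is conjugate to $k\beta k^{-1}c_2^{-1}$. The axis of $c_2^{-1}$ is joined to that of $c_0$ by a seam, so it has an axis frame $k'=ka_{R/2}v\in\cH$ with $|v|\le Ce^{-R/2}$. Conjugating by $k'$ turns our element into $v^{-1}\beta v\,a_{2R}$, and Lemma \ref{closing} gives the bound. For $y_2y_1^{-1}$, which is conjugate to $k\beta k^{-1}c_1^{-1}$, use the seam at $ka_{-R/2}o$.
\end{proof}

\subsection{Closed assemblies are nearly geodesic}

\begin{prop}\label{geodesic}
Consider a closed connected $\delta$-assembly in which the edges of shear $0$ form a forest whose components have diameter at most $\ell$. If $(\ell+1)R\delta$ is small, there is a $C(\ell+1)R\delta$-geodesic immersion $f\from S\to M$ that is in the given homotopy class on each pants.
\end{prop}

\begin{proof}
We first show that a geodesic segment of length $2$ in $S$ crosses at most $C(\ell+1)R$ cuffs. For $\ell=0$ this is an estimate of \cite{KM12}, and the argument is the same. It suffices to treat a segment of small length $c$ in $\H^2$, crossing lifted cuffs $l_1,\dots,l_N$ in order. Orient them coherently. Since $c$ is small, $l_i$ and $l_{i+1}$ are joined by a seam. Let $t_i$ be the signed distance along $l_i$ from this seam to the crossing point, and let $d_i$ be the length of the segment between $l_i$ and $l_{i+1}$. At offset $t$ with $|t|\le R/2$ the two cuffs are at distance comparable to $e^{-R/2}\cosh t$. Hence $|t_i|<R/2-2$ if $c$ is small enough.

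On each side of $l_{i+1}$ the seams are spaced $R$ apart, and the two families differ by the shear $s_{i+1}$, in a direction fixed by the orientation of $S$. So, for a suitable choice of sign,
\[
t_{i+1}\equiv t_i+s_{i+1}+O(d_i)\pmod R .
\]
The bound on $|t_i|$ makes this an equality of real numbers. Summing gives $\sum s_i\le CR$. At most $\ell$ consecutive shears vanish, so $N\le C(\ell+1)R$.

The assembly determines a homomorphism $\pi_1(S)\to\Gamma$. To each $q$ in the universal cover $\H^2$ of $S$ we assign, equivariantly, the plane $\iota_q$ of a nearest edge of the spine in the pants containing $q$. If $q,q'$ lie in one lifted pants and $d(q,q')\le2$, then $\iota_q$ and $\iota_{q'}$ are $C\delta$-close at $q$. By Lemma \ref{slot} and the matching condition, the planes from the two sides of a lifted cuff are $C\delta$-close along one period, and hence along the whole cuff. Therefore $\iota_q$ and $\iota_{q'}$ are $C(\ell+1)R\delta$-close at $q$ whenever $d(q,q')\le2$.

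Fix a smooth radial probability density $\varphi(q,\cdot)$ supported in the unit disc about $q$. Let $\tilde f(q)$ be the center of mass of the points $\iota_{q'}(q)$ with respect to $\varphi(q,q')\,dq'$. This map is equivariant. The center of mass depends smoothly on its data, so on the unit disc about $q$ the map $\tilde f$ is $C(\ell+1)R\delta$-close to $\iota_q$ in $C^2$.
\end{proof}

\subsection{The homology class and the Euler number}\label{sec:invariants}

Let $Y$ be the disjoint union of the closed geodesics of $M$, and let $H_2(M,Y;\Z)$ be the relative homology of the map $Y\to M$. Since $M$ is aspherical and centralizers of cuffs are cyclic, each pants has a well-defined class $[\Pi]\in H_2(M,Y;\Z)$, and $[\overline\Pi]=-[\Pi]$. We define the \emph{class} of an assembly to be $\sum[\Pi]$. For a closed assembly it is the image of $f_*[S]$. The map $H_2(M;\Z)\to H_2(M,Y;\Z)$ is injective, so the class determines $f_*[S]$.

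When $X=\H^4_\R$ we have $\cZ=\SO(2)$, and we can think of twists as angles. Conjugation by $j$ inverts $\cZ$, so a slot and its reverse have the same twist. Matched slots have nearly opposite twists.

\begin{lem}\label{eulerformula}
In Proposition \ref{geodesic} let $X=\H^4_\R$. Assign to each slot a real number $\theta$ that is within $1/100$ of its twist modulo $2\pi$, so that paired slots receive opposite numbers. For a pants $\Pi$, let $e(\Pi)$ be the integer nearest to $(\theta_0+\theta_1+\theta_2)/2\pi$. Then, up to a universal sign, the normal Euler number of $f$ is $\sum e(\Pi)$.
\end{lem}

\begin{proof}
The frames $xu_i$ trivialize the normal bundle of $f$ near each edge of the spine. Up to small errors these trivializations agree at the first vertex, and differ by the $z_i$ at the second. This identifies the normal bundle over $\Pi$ with the flat bundle whose boundary holonomies are the twists. By Lemma \ref{slot}, along each cuff the flat sections are close to parallel frames along the closed geodesic.

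Rotating such a frame at a constant rate through the angle $-\theta$ closes it up, apart from a small jump. So $\theta$ determines a homotopy class of trivializations along the cuff. The paired slot traverses the cuff in the other direction and has the opposite number, so it determines the same class. The Euler number of a flat circle bundle relative to these trivializations is $\pm e(\Pi)$. Now add over the pants.
\end{proof}

\section{The measure on feet and the construction of hinges}\label{sec:feet}

From now on $\eta=R^{-2}$, and we call $\gamma\in\Gamma$ \emph{good} if $\dev(\gamma)<\eta$. For each $R$ there are finitely many conjugacy classes of good elements.

\subsection{Counting connections}

Normalize Haar measure so that $\Gamma\bs\cG$ has volume one. We use exponential mixing \cite{Moo87,KlM96}: there are $q_0>0$ and $l$ such that, for smooth functions $\phi,\phi'$ on $\Gamma\bs\cG$,
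\begin{equation}\label{eq:mixing}
\Big|\int\phi(g)\phi'(gh)\,dg-\int\phi\int\phi'\Big|\le Ce^{-q_0d(o,ho)}\|\phi\|_{C^l}\|\phi'\|_{C^l}.
\end{equation}
Let $B$ be the Haar measure of $\{\rho_i<2\}$, which does not depend on $i$. This set is covered by $C\delta^{-C}$ two-sided translates of $\{\rho_i<\delta\}$, so
\begin{equation}\label{eq:box}
\mathrm{vol}\{\rho_i<\delta\}\ge c\,\delta^CB .
\end{equation}
The next lemma is the usual passage from mixing to counting \cite{EM93}.

\begin{lem}\label{count}
There is $q>0$ with the following property. Suppose $\Psi\from\cG\to[0,1]$ is supported in $\{\rho_i<1\}$ and satisfies $|\Psi(uhu')-\Psi(h)|\le\Lambda(|u|+|u'|)$, where $\Lambda\ge1$. Then for all frames $x,y$,
\[
\Big|\sum_{y'\in\Gamma y}\Psi(x^{-1}y')-\int_\cG\Psi\Big|\le C\Lambda e^{-qR}B .
\]
\end{lem}

\begin{proof}
Let $\delta=e^{-qR}$. Replace $x,y$ by $xu,yu'$, and average over $u,u'$ with respect to a smooth probability density on the $\delta$-ball about $1$. Let $\phi_x,\phi_y$ be the resulting densities on $\Gamma\bs\cG$. By unfolding, the averaged sum equals
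\[
\int_\cG\Psi(h)\int_{\Gamma\bs\cG}\phi_x(g)\phi_y(gh)\,dg\,dh .
\]
By \eqref{eq:mixing}, the inner integral is $1+O(\delta^{-C}e^{-q_0R})$ on $\{\rho_i<2\}$, and this is $1+O(\delta)$ if $q$ is small. The same computation for the indicator function of $\{\rho_i<2\}$ shows that at most $2B$ terms have $\rho_i(x^{-1}y')<3/2$. Averaging changes each of those terms by at most $2\Lambda\delta$, and it does not change the others.
\end{proof}

Taking $\Psi=(1-R^N\rho_i)_+$ and using \eqref{eq:box}, we obtain:

\begin{cor}\label{connect}
Fix $N$. If $R$ is large, then for all frames $x,y$ and each $i$ there is $y'\in\Gamma y$ with $\rho_i(x^{-1}y')<R^{-N}$.
\end{cor}

\subsection{The measure of feet}

For a good $\gamma$ with centralizer $\Gamma_\gamma$, let
\[
\cN_\gamma=\Gamma_\gamma\bs\{\text{axis frames for }\gamma\}/\cZ .
\]
This is a bundle over a circle with fiber the sphere $\cM/\cZ$. It is connected and has diameter at most $CR$. The \emph{position} of a slot $(\gamma,\xi)$ is the class of $\hat\xi$ in $\cN_\gamma$. Let $\tau$ be the isometry $\hat\xi\mapsto\hat\xi a_{-1}j$ of $\cN_\gamma$. Since
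\begin{equation}\label{eq:tau}
(\xi wj)\,a_1w=\xi a_{-1}j,
\end{equation}
the reverse of a slot at position $\nu$ is matched with shear $1$ to a slot at position $\tau\nu$.

Fix a constant $D$, larger than twice the constant in Lemma \ref{extend}(b). Let $\chi(g)=(1-\dev(g)/\eta)_+$ and $\kappa_i(h)=(1-\rho_i(h)/D\eta)_+$. Define
\[
\omega(h_0,h_1,h_2)=\prod_{i}\kappa_i(h_i)\,\chi(h_ih_{i+1}^{-1}).
\]
The tuples $(x;y_0,y_1,y_2)$ with the $y_i$ in one orbit, taken modulo $\Gamma$, form a covering space of $(\Gamma\bs\cG)^2$. Let $\mu$ be Haar measure on this space multiplied by $\omega(x^{-1}y_0,x^{-1}y_1,x^{-1}y_2)$. It is a finite measure, carried by untwisted $D\eta$-pants with good cuffs, and it is invariant under rotation and reversal. Let $\mu_\gamma$ be the measure on $\cN_\gamma$ given by the positions of the slots $i=0$ whose cuff is conjugate to $\gamma$. Put $m_\gamma=\chi(\gamma)B$.

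\begin{prop}\label{feet}
For each good $\gamma$ there is a $\tau$-invariant measure $\mu'_\gamma$ on $\cN_\gamma$ that gives every ball of radius $\eta$ mass at least $R^{-C}m_\gamma$, and that differs from $\mu_\gamma$ by at most $CR^3e^{-qR}m_\gamma$ in total variation.
\end{prop}

\begin{proof}
The pants in question are parametrized by $(x,y_1)\in\Gamma_\gamma\bs(\cG\times\cG)$ and $y_2\in\Gamma y_1$, with $y_0=\gamma y_1$. Write $h_i=x^{-1}y_i$. The measure $\mu_\gamma$ is the push-forward, under the position of the foot $xk$, of
\[
\sum_{y_2\in\Gamma y_1}\omega(h_0,h_1,x^{-1}y_2)\,dx\,dy_1 .
\]
Define $\mu'_\gamma$ in the same way, with $\int_\cG\omega(h_0,h_1,h)\,dh$ in place of the sum.

As a function of $h$, the weight $\omega(h_0,h_1,h)/\chi(\gamma)$ satisfies the hypothesis of Lemma \ref{count} with $\Lambda=C/\eta$, by Lemma \ref{lipschitz}. It vanishes unless $\kappa_0(h_0)\kappa_1(h_1)>0$. In that case, by Lemma \ref{slot}, $x$ is within $C$ of an axis frame $\hat\xi$ and $y_1$ is within $C$ of $\hat\xi a_{-R}$. These pairs $(x,y_1)$ have total volume at most $CR$. This proves the bound on the total variation.

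The isometry $T=\hat\xi a_{-1}\sigma\hat\xi^{-1}$ does not depend on the axis frame $\hat\xi$, and it commutes with $\Gamma_\gamma$. Either both $T$ and $\zeta$ lie in $\cG$ or neither does. So $(x,y_1)\mapsto(Tx\zeta,Ty_1\zeta)$ is a measure-preserving map of $\Gamma_\gamma\bs(\cG\times\cG)$. It conjugates $h_0$ and $h_1$ by $\zeta$, and $\omega$ is invariant under simultaneous conjugation by $\zeta$. It sends the foot $\xi$ to $T\xi\zeta$, and $T\hat\xi\zeta=\hat\xi a_{-1}j$. Hence $\mu'_\gamma$ is $\tau$-invariant.

Finally, let $\xi$ be any axis frame. We can write $\xi^{-1}\gamma\xi=a_{2R}\beta^2$ with $\|\beta\|<\eta/2$. Take $x$ and $y_1$ from Lemma \ref{extend}(b). Move each of them by at most $c\eta$, keeping $y_0=\gamma y_1$, and let $h$ range over $\{\rho_2<c\eta\}$. By Lemmas \ref{extend}(b) and \ref{lipschitz}, every factor of $\omega(h_0,h_1,h)$ other than $\chi(\gamma)$ is at least $1/4$. The position of the foot stays within $\eta$ of $\xi$. The lower bound now follows from \eqref{eq:box}.
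\end{proof}

\subsection{Hinges}

The graph of a closed assembly is trivalent. We call the assembly \emph{bridgeless} if every edge of the graph lies on a cycle.

\begin{prop}\label{background}
For each good $\gamma$ there is a closed, connected, bridgeless $C\eta$-assembly $S_\gamma$ of class zero with the following properties. Its pants are untwisted, its cuffs are good, its shears are all $1$, and the positions of its slots with cuff $\gamma$ are $2\eta$-dense in $\cN_\gamma$.
\end{prop}

\begin{proof}
Let $\gamma'$ be good, and let $E\subset\cN_{\gamma'}$ be closed and nonempty. Suppose the $3\eta$-neighborhood $E^*$ of $\tau E$ is not all of $\cN_{\gamma'}$. By connectedness there is a point at distance exactly $2\eta$ from $\tau E$, so $E^*\setminus\tau E$ contains a ball of radius $\eta$. For large $R$, Proposition \ref{feet} then gives
\[
\mu_{\gamma'}(E^*)\ge\mu_{\gamma'}(E)+\tfrac12R^{-C}m_{\gamma'} .
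\]
It also shows that every ball of radius $\eta$ has positive $\mu_{\gamma'}$-measure.

There are finitely many classes $\gamma'$. So we can approximate $\mu$ by a finitely supported rational measure on $\{\omega>0\}$, invariant under reversal, and clear denominators. This gives a finite collection $\cP$ of pants such that, for every good $\gamma'$:
\begin{enumerate}[(i)]
\item the positions of the slots with cuff $\gamma'$ are $2\eta$-dense in $\cN_{\gamma'}$;
\item for each set $A$ of these slots, at least $\#A$ of them lie within $5\eta$ of the $\tau$-images of the positions of $A$.
\end{enumerate}
By Hall's theorem there is a permutation $\pi$ of these slots such that $\pi(s)$ lies within $5\eta$ of the $\tau$-image of $s$. Pair $\pi(s)$ with the reverse of $s$. Do this for one member of each pair of classes $\{\gamma',\gamma'^{-1}\}$; the two are distinct because $\Gamma$ is torsion-free. By \eqref{eq:tau} we obtain a closed $C\eta$-assembly with all shears $1$. Pass to the bipartite double cover of its graph. A regular bipartite graph of degree three has no bridges, so the new assembly is bridgeless.

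Consider the equivalence relation on unoriented good geodesics generated by being cuffs of one pants of $\cP$. Keep only the pants whose cuffs are equivalent to $\gamma$. They form a union of components. They are also invariant under reversal, so their total class is zero.

It remains to make the assembly connected. Call two components \emph{adjacent} if they contain slots with the same cuff whose positions are within $5\eta$. Exchanging the partners of two such slots merges the two components. The result is again bridgeless, since a cycle through either of the old edges can be rerouted through the other component. By (i) and the connectedness of $\cN_{\gamma'}$, all components with a cuff $\gamma'$ are linked by adjacencies. Hence all the components we have kept are so linked.

Suppose there are $N$ of them. Replace each by $N$ copies of itself, merged by exchanges at identical slots; this does not change the quality of any match. Now make one exchange for each edge of a spanning tree of the adjacency graph. There are enough copies to use each pair of slots at most once, so all matches remain $C\eta$-matches.
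\end{proof}

\begin{cor}[Hinges]\label{hinge}
For each good $\gamma$ there is an even number $n_\gamma$ with the following property. Given any two slots of $C\eta$-pants, with cuffs $\gamma$ and $\gamma^{-1}$, there is a connected $C\eta$-assembly of class zero with exactly two free slots, which are $C\eta$-matched with shear $1$ to the given ones. It consists of $n_\gamma$ untwisted pants with good cuffs, and all its shears are $1$.
\end{cor}

\begin{proof}
Let the slots be $(\gamma,\xi)$ and $(\gamma^{-1},\xi')$. Choose points $\nu_0,\dots,\nu_N\in\cN_\gamma$ with steps at most $\eta$, leading from the position of $\xi$ to that of $\xi'a_1w$. We can take $N$ to depend only on $R$ and $M$.

For each $i$ take a copy of $S_\gamma$, and undo one pair whose slot with cuff $\gamma$ lies within $2\eta$ of $\nu_i$. The copy remains connected. Pair its free slot with cuff $\gamma$ to the free slot with cuff $\gamma^{-1}$ of the next copy. The two slots left free, in the first and last copies, match the given ones.
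\end{proof}

We call this assembly a \emph{hinge}. From now on $K_0$ denotes constants that may depend on $R$ as well as on $M$, but not on the homology class. In particular we may assume $n_\gamma=n_{\gamma^{-1}}\le K_0$ for all good $\gamma$.

\section{Triangulations and the main theorems}\label{sec:final}

Let $m=\lceil3\log_2R\rceil$, and let $\delta=R^{-N}$. The construction below loses a constant factor in precision $m+2$ times. We fix $N$, depending only on $M$, so large that $C^{m+2}\delta\le R^{-3}$ for that factor $C$.

\subsection{Pants from a triangulated surface}\label{sec:triangles}

Let $\mathcal L\subset H_2(M;\Z)$ be the image of $H_2(V;\Z)$.

\begin{lem}\label{lift}
If $X=\H^2_\C$, then $\mathcal L$ is the kernel of $c_1(M)$. Otherwise $\mathcal L=H_2(M;\Z)$.
\end{lem}

\begin{proof}
Every class is represented by a map from a closed connected oriented surface. If the fiber of $V\to M$ is simply connected, this map lifts to $V$. If $X=\H^3_\R$, then $V$ is the oriented frame bundle, which is trivial. If $X=\H^2_\C$, then $V$ is the unitary frame bundle, and the map lifts exactly when $c_1$ vanishes on it.
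\end{proof}

Let $\alpha\in\mathcal L$. Choose a closed connected oriented surface $\Sigma$ and a map $F\from\Sigma\to V$ whose projection to $M$ represents $\alpha$. Lift it to an equivariant map $\tilde F\from\tilde\Sigma\to\cG/\cZ$. Triangulate $\Sigma$ so that adjacent vertices of $\tilde\Sigma$ have images within $\delta$ of each other. After a barycentric subdivision, we can color the vertices by $\Z/3\Z$ so that each triangle has all three colors.

We can do this with at most $K_0(1+|\alpha|)$ triangles. Indeed, fix maps representing a finite symmetric generating set of $\mathcal L$, each sending a disc to the same point of $V$. Triangulate them once and for all, and take connected sums within those discs. The word length of $\mathcal L$ is comparable to $|\cdot|$. Subdividing further if necessary, we can also arrange that there are at least $E$ edges, for any given $E$, with at most $K_0(1+|\alpha|+E)$ triangles.

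Fix a frame $y$. For each vertex $v\in\tilde\Sigma$ of color $i$, choose a frame $x_v$ over $\tilde F(v)$. By Corollary \ref{connect}, choose $y_v\in\Gamma y$ with $\rho_i(x_v^{-1}y_v)<\delta$. Make both choices equivariantly. For a triangle $T$ with vertices $v_0,v_1,v_2$ of colors $0,1,2$, put
\[
\Pi_T=(x_{v_0};\,y_{v_0},y_{v_1},y_{v_2}).
\]
The element $x_{v_0}^{-1}x_{v_i}$ is within $\delta$ of $\cZ$, and $\cZ$ commutes with $p_i$. So $\Pi_T$ is a $C\delta$-pants. If two triangles share an edge, their pants have the same cuff there, and their feet are $C\delta$-close modulo $\cZ$.

Let $\varepsilon_T=\pm1$ record whether the colors of $T$ occur in the positive cyclic order. Adjacent triangles have opposite signs.

\begin{lem}\label{class}
With the appropriate convention for the sign, $\sum_T\varepsilon_T[\Pi_T]=\alpha$.
\end{lem}

\begin{proof}
Take $\Sigma$ and a copy of $\Sigma$ with the opposite orientation, and join them by a tube at each vertex. Map the resulting surface $\Sigma'$ to $M$ as follows. On the first copy use the projection of $F$. Send the second copy to the point $\Gamma yo$. Send the tube at $v$ to the projection of the segment $[x_vo,y_vo]$. This map represents $\alpha$.

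The two copies of each edge, joined through the tubes, form a simple closed curve. These curves cut $\Sigma'$ into pairs of pants, one for each triangle $T$. The pants of $T$ retracts to a theta graph, whose edges are mapped, up to homotopy, to the segments $[x_{v_0}o,y_{v_i}o]$. So this pants is $\Pi_T$ or $\overline\Pi_T$, according to the cyclic order of the colors.
\end{proof}

\subsection{Untwisting the cuffs}\label{sec:trees}

The group $\cZ$ is compact and connected, so each of its elements is $\exp\theta$ for some $\theta$ in its Lie algebra with $|\theta|\le C$.

\begin{lem}\label{tree}
Let $(\gamma,\xi)$ be a slot of a $C\delta$-pants, with twist $\exp\theta$ and $|\theta|\le C$. There is an $R^{-3}$-assembly whose graph is a rooted binary tree with $m$ levels and whose shears are all $0$, with the following properties.
\begin{enumerate}[(a)]
\item One free slot of the root is matched with shear $0$ to $(\gamma,\xi)$.
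\item A pants at level $l$ has twist $\exp(-\theta/2^{l-1})$ on the slot facing $(\gamma,\xi)$, and twist $\exp(\theta/2^l)$ on the other two.
\item All the other free slots have good cuffs.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{slot}, $\hat\xi w$ is an axis frame for $\gamma^{-1}$, and
\[
(\hat\xi w)^{-1}\gamma^{-1}(\hat\xi w)=a_{2R}\beta_0\beta_1,
\]
where $\beta_0=\exp(-\theta/2)$ and $\beta_1\in\cB$ is within $C\delta$ of $\beta_0$. Lemma \ref{extend}(a) and Corollary \ref{connect} give a pants with slot $(\gamma^{-1},\hat\xi w)$ and with twists $\exp(-\theta),\exp(\theta/2),\exp(\theta/2)$. This is the root.

Repeat the construction on the two new slots, for $m$ levels in all. Each level multiplies the precision by a constant, so the final precision is at most $R^{-3}$. By Lemma \ref{slot}, the last cuffs have $\dev\le C2^{-m}+CR^{-3}<\eta$.
\end{proof}

We now build a closed assembly. Take $\Pi_T$ for each triangle with $\varepsilon_T=1$, and $\overline\Pi_{T'}$ for each triangle with $\varepsilon_{T'}=-1$. Each edge of $\Sigma$ lies in one triangle $T$ of the first kind and one triangle $T'$ of the second. For each edge, do the following.
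\begin{enumerate}
\item Choose a logarithm $\theta$ of the twist of the corresponding slot of $\Pi_T$, and attach to this slot the tree of Lemma \ref{tree}.
\item Attach the reverse of the same tree to the corresponding slot of $\overline\Pi_{T'}$. This is a match of shear $0$. Indeed the root also matches the slot of $\Pi_{T'}$, and reversal preserves matches of shear $0$.
\item Each remaining free slot of the tree has a good cuff $\gamma$, and its reverse has cuff $\gamma^{-1}$. Join the two by a hinge.
\end{enumerate}
The result $\mathcal A$ is a closed $C\eta$-assembly, and it is connected because $\Sigma$ is. The edges of shear $0$ form one tree of diameter at most $2m$ for each triangle. The classes of the trees cancel in pairs and the hinges have class zero. So $\mathcal A$ has class $\alpha$, by Lemma \ref{class}. The number of its pants is at most $K_0$ times the number of triangles.

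\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rankone}]
Given $\epsilon$, fix $R$ so large that all the preceding statements hold and $C(2m+1)R\eta<\epsilon$. This is possible because $m=O(\log R)$ and $\eta=R^{-2}$. For $\alpha\in\mathcal L$, Proposition \ref{geodesic} applied to $\mathcal A$ gives an $\epsilon$-geodesic immersion in the class $\alpha$, of some genus $g_0\le K_0(1+|\alpha|)$.

To vary the genus, choose a pants $\Pi$ in one of the hinges. Let $\gamma_0,\gamma_1,\gamma_2$ be its cuffs, and put
\[
h=(n_{\gamma_0}+n_{\gamma_1}+n_{\gamma_2})/2\le K_0 .
\]
Consider the following two operations.
\begin{enumerate}[(A)]
\item Insert a hinge between each slot of $\Pi$ and its partner.
\item Take two copies of $\Pi$ and one of $\overline\Pi$. Use hinges to join the three slots of $\overline\Pi$ to slot $0$ of the first copy and to slots $1$ and $2$ of the second. The result is connected, and its free slots are exactly those of $\Pi$. Substitute it for $\Pi$.
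\end{enumerate}
Both operations keep the assembly closed and connected, preserve its class, and create only matches of shear $1$. Both leave a copy of $\Pi$, so they can be repeated. Operation (A) raises the genus by $h$, and (B) raises it by $h+1$. Every integer at least $h^2$ is a non-negative combination of $h$ and $h+1$. Hence every genus $g\ge g_0+h^2$ occurs.

By Lemma \ref{lift}, only the last claim of Theorem \ref{rankone} remains. Suppose $X=\H^2_\C$ and $f$ is $\epsilon$-geodesic with $\epsilon$ small. The tangent planes of $f$ are close to real planes, so they contain no complex line. Thus $f^*TM\cong TS\otimes\C$, and $c_1$ vanishes on $f_*[S]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euler}]
In Section \ref{sec:triangles}, take a triangulation with $E\ge|e|$ edges and at most $K_0(1+|\alpha|+|e|)$ triangles. In Section \ref{sec:trees}, allow any logarithms $\theta\in[-3\pi,3\pi]$.

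To apply Lemma \ref{eulerformula}, we assign numbers to the slots. The two slots of $\Pi_T$ and $\overline\Pi_{T'}$ at an edge both receive the number $\theta$ of that edge. The slots of the two trees receive the numbers in Lemma \ref{tree}(b), except that the slots paired with hinges receive $0$. All slots of hinges receive $0$. For large $R$ this assignment satisfies the hypothesis of Lemma \ref{eulerformula}, and $e(\Pi)=0$ for every pants in a tree or a hinge. So the Euler number is $\pm\sum_Te_T$, where $e_T$ is $1/2\pi$ times the sum of the three numbers $\theta$ on the edges of $T$, rounded to the nearest integer. Up to an error that tends to zero with $1/R$, this quotient is already an integer, because the three twists of a pants have trivial product.

First take every $\theta$ in $[-\pi,\pi]$. Then $|e_T|\le1$, so the Euler number $e_0$ satisfies $|e_0|\le E$. Also
\[
e_0\equiv\langle w_2(M),\alpha\rangle\equiv\alpha\cdot\alpha\equiv e\pmod 2 .
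\]
Changing one $\theta$ by $2\pi$, in either direction, changes $e_T$ by one for both triangles at that edge, and so changes the Euler number by two in the corresponding direction. Since $|e-e_0|\le2E$, we reach $e$ by changing at most $E$ edges, each once.

The resulting assembly has class $\alpha$ and genus at most $K_0(1+|\alpha|+|e|)$. Operations (A) and (B) add only untwisted pants, whose slots receive the number $0$, so they preserve the Euler number. As before, they give every larger genus after a further increase of at most $K_0$.
\end{proof}

\end{document}
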